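\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
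\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\spe}{sp}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[The GKZ Theorem over the full $p$-adic Hecke algebra]{The Gross--Kohnen--Zagier Theorem over the full $p$-adic Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Heegner points are proportional to the coefficients of a $p$-adic Jacobi form over every primitive, residually irreducible component of the $p$-adic Hecke algebra of $\PGL_2$, for $p\geq5$. This extends a theorem of Longo and Nicole from a disc in a Hida family to two-dimensional families containing forms of all slopes. All discriminants are allowed, and nothing is assumed about heights, root numbers or $L$-values.
\end{abstract}

\maketitle

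\section{Introduction}

Let $f$ be a newform of weight $2$ on $\Gamma_0(N)$ with root number $-1$. Gross, Kohnen and Zagier \cite{GKZ} proved that the $f$-components of the Heegner divisors on $X_0(N)$ lie on a line. Their coordinates on this line are the Fourier coefficients of a Jacobi form, and are given by integrals of $f$ over geodesic cycles. The theorem was completed and generalised by Borcherds \cite{Bor} and Yuan--Zhang--Zhang \cite{YZZ}.

Longo and Nicole \cite{LN} showed that this relation deforms $p$-adically. For a residually irreducible Hida family they prove an identity $\cZ_{n,r}=\cL_{n,r}\cdot\Phi^{\text{\'et}}$, where $\cZ_{n,r}$ is a normalisation of Howard's Big Heegner point \cite{Ho} and $\cL_{n,r}$ interpolates geodesic integrals. Their identity holds near a weight congruent to $2$ modulo $p-1$, for discriminants in which $p$ splits. It assumes a condition on the root number, the generic non-vanishing of a derivative, and the positivity of the height pairing on Heegner cycles.

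After its critical twist, a Hida family is a curve on a surface, the generic fibre of the $p$-adic Hecke algebra of $\PGL_2$. This surface contains every newform with trivial character and the given tame level and residual representation, including those which are supercuspidal at $p$. It carries no $U_p$-eigenvalue and no ordinary filtration, and the root number is not constant on it. In this paper we prove the GKZ Theorem on this surface.

We now state the results. Fix a prime $p\geq5$ and an integer $N\geq1$ prime to $p$. Let $\cO$ be the ring of integers of a sufficiently large finite extension $E/\Q_p$, with uniformiser $\varpi$ and residue field $\F$. Let $\cG$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and write $H^i(\Q,-)$ for its continuous cohomology. Let $\h$ be a local factor, with maximal ideal $\m$, of the completed $\cO$-algebra generated by the operators $T(\ell)$, $\ell\nmid Np$, on the spaces $S_2(\Gamma_0(Np^n))$, $n\geq0$. As in \cite{LN}, we assume throughout that \emph{the residual representation $\bar\rho$ is absolutely irreducible}. There is then a representation $\T$ of $\cG$, free of rank two over $\h$, with cyclotomic determinant. Let $\cR$ be a \emph{primitive branch} of $\h$, that is, the quotient by a minimal prime which does not come from a proper divisor of $N$. Put $\cK=\mathrm{Frac}(\cR)$.

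An \emph{index pair} $(D,r)$ consists of an integer $D<0$ and a class $r$ modulo $2N$ with $D\equiv r^2\bmod 4N$. Fix an auxiliary index pair $(D_0,r_0)$ such that $D_0$ is fundamental and all primes dividing $2Np$ split in $\Q(\sqrt{D_0})$. For each of the four classes $d\in\Q_p^\times/\Q_p^{\times2}$ we define an $\h$-module $\Lambda_d$. If $D$ is in the class $d$, the Heegner points of discriminant $D$ and the geodesics of discriminant $DD_0$ give elements
\[
\cZ_{D,r}\in H^1(\Q,\T\otimes_\h\Lambda_d),\qquad \cL_{D,r}\in\Lambda_d .
\]
Only the second depends on $D_0$. Choosing a basis of $\Lambda_d$ is the analogue of choosing a $p$-adic period. Our first result describes the elements $\cL_{D,r}$.

\begin{theorem}\label{thmA}
\begin{enumerate}
\item Each $\Lambda_d$ is finitely generated over $\h$, and $\dim_\cK\Lambda_d\otimes_\h\cK=1$.
\item The series $\mathbb S_d=\sum\cL_{D,r}\,q^n\zeta^r$, summed over the $(n,r)$ for which $D=r^2-4Nn$ is negative, of class $d$ and not divisible by $p^2$, is a $p$-adic Jacobi cusp form of index $N$ in the sense of Definition \ref{defJ}.
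\item For infinitely many choices of $D_0$, the element $\cL_{D_0,r_0}$ is non-zero in $\Lambda_1\otimes_\h\cK$.
\end{enumerate}
\end{theorem}

The omitted discriminants give nothing new, since $\cL_{p^2D,pr}=\cL_{D,r}$. Choose $D_0$ as in (3). Our main result is the following.

\begin{theorem}\label{thmB}
There is a unique class $\Phi\in H^1(\Q,\T\otimes_\h\cR)\otimes_\cR\cK$ such that
\[
\cZ_{D,r}=\Phi\otimes\cL_{D,r}
\]
over $\cK$ for every index pair $(D,r)$. These identities hold simultaneously on a dense Zariski open subset of $\mathrm{Spec}(\cR)$.
\end{theorem}

Here $D$ need not be fundamental or prime to $Np$, and $p$ may be split, inert or ramified in $\Q(\sqrt D)$.

Next we remove the denominators. By a \emph{point} $y$ we mean either $\m$ or a closed point of $\mathrm{Spec}(\h[1/p])$. Write $\h_y$ for its local ring and $k(y)$ for its residue field, and put $\rho_y=\T\otimes k(y)$. Call $y$ \emph{unobstructed} if $H^2(\Q,\mathrm{ad}^0\rho_y)=0$. Call it \emph{exceptional} if $\rho_y|_{G_{\Q_p}}$ has a one-dimensional subquotient whose square is trivial. The point attached to a non-CM newform of any even weight is unobstructed, by the vanishing of its adjoint Selmer group \cite{NT} and Poitou--Tate duality. It is exceptional only if the weight is $2$ and the component at $p$ is a twist of the Steinberg representation.

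\begin{theorem}\label{thmC}
Let $y$ be an unobstructed point of $\cR$. Then $\h_y$ is regular, and is isomorphic to $\cO[\![X_1,X_2]\!]$ if $y=\m$. The double dual of each $\Lambda_{d,y}$ is free of rank one, and $\Lambda_{d,y}$ is itself free if $y$ is not exceptional. In bases of these double duals, we have
\[
\cL_{D,r}=\lambda\, c_{D,r},\qquad \cZ_{D,r}=c_{D,r}\,\Phi_y\qquad\text{for all }(D,r),
\]
where $\lambda\in\h_y$, the $c_{D,r}\in\h_y$ have no common factor, and $\Phi_y\in H^1(\Q,\T)\otimes_\h\h_y$.
\end{theorem}

This relation can be restricted to any family through $y$. Remark \ref{remLN} explains the connection with the objects of \cite{LN}. Finally, $\Phi$ controls first derivatives.

\begin{corollary}\label{corD}
The class $\Phi$ is non-zero if and only if $L'(f,1)\neq0$ for all weight two newforms $f$ of root number $-1$ on $\cR$ outside a proper closed subset. This holds as soon as one weight two newform of level $Np^n$ and analytic rank one defines an unobstructed, non-exceptional point of $\cR$.
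\end{corollary}

For instance, $\Phi\ne0$ on the branch through any non-CM elliptic curve of conductor $N$ and analytic rank one with irreducible $p$-torsion. We do not prove that $\Phi\neq0$ on every branch.

\begin{remark}
Heegner classes were interpolated in ordinary families in \cite{Ho,Dis} and in Coleman families in \cite{JLZ,BL}. The interpolation of geodesic integrals goes back to Stevens \cite{St}. Our use of completed homology is modelled on the work of Nakamura \cite{Nak} and Colmez--Wang \cite{CW} on Kato's Euler system. The homology of a torus gives a module of rank two, which we cut down to $\Lambda_d$ using the normaliser of the torus. This step was suggested by the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. The restriction to tori of mod $p$ and $p$-adic representations of $\GL_2(\Q_p)$ has been studied by Morra \cite{Mo2}, Dospinescu \cite{Dos} and Chen--Wang \cite{ChW}. Lemmas \ref{modp} and \ref{noforms} overlap with their results, and we include proofs in the form we need.
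\end{remark}

\section{Theta lifts}\label{sec2}

In this section we compare Heegner divisors with geodesic cycles for a single form of weight two, allowing arbitrary test functions at $p$.

Let $G=\PGL_2$ act by conjugation on the space $V$ of matrices of trace zero. We identify $\smallmat b{2c}{-2a}{-b}$ with the quadratic form $[a,b,c]$, of discriminant $b^2-4ac$. For a compact open subgroup $J\subset G(\A_f)$, let $X_J/\Q$ be the compactification of $G(\Q)^+\backslash\mathcal H\times G(\A_f)/J$. If $x\in V(\Q)$ has negative discriminant, let $z_x\in\mathcal H$ be its root. If $x$ has positive discriminant, let $c_x$ be the geodesic joining its roots, oriented towards the eigenline of $x$ with positive eigenvalue.

Let $S$ be the set of primes dividing $2Np$, and let $\chi_0$ be the quadratic character of $\Q(\sqrt{D_0})$. Choose $\delta\in\prod_{\ell\in S}\Z_\ell^\times$ with $\delta^2=D_0$ and $\delta\equiv r_0\bmod 2N$. For $\ell\mid D_0$ define a function $\mathrm{gen}_\ell$ on $V(\Q_\ell)$ as follows. If $x\in V(\Z_\ell)$ reduces to a non-zero degenerate form, $\mathrm{gen}_\ell(x)$ is the Legendre symbol of any non-zero value of that form. Otherwise it is $0$. For a Schwartz function $\varphi$ on $V(\Q_S)$ put
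\[
\varphi^{(1)}=\varphi\otimes\bigotimes_{\ell\notin S}1_{V(\Z_\ell)},\qquad
\varphi^{(2)}=\varphi(\delta^{-1}\,\cdot)\otimes\bigotimes_{\ell\mid D_0}\mathrm{gen}_\ell\otimes\bigotimes_{\ell\nmid 2NpD_0}1_{V(\Z_\ell)} .
\]
If $J$ fixes $\varphi$ and is maximal outside $S$, and $D<0$, define
\[
Z_J(D,\varphi)=\sum_{\disc x=D}\frac{\varphi^{(1)}(g^{-1}x)}{\#\Gamma_{x,g}}\,[z_x,g],
\]
\[
C_J(D,\varphi)=\sum_{\disc x=DD_0}\chi_0(\det g)\,\varphi^{(2)}(g^{-1}x)\,[\Gamma_{x,g}\backslash c_x,g].
\]
The sums run over the $G(\Q)^+$-orbits of pairs $(x,gJ)$, and $\Gamma_{x,g}$ is the stabiliser of the pair. The first is a divisor defined over $\Q$, and the second is a $1$-cycle relative to the cusps. Both are compatible with pull-back in $J$ and with the action of $G(\Q_S)$.

Both are also unchanged when $\varphi(x)$ is replaced by $\varphi(-x)$. For $C_J$, this holds because $c_{-x}=-c_x$ and $\prod\mathrm{gen}_\ell$ is odd. Complex conjugation sends $[c_x,g]$ to $[c_{\iota x},\iota g]$, where $\iota=\smallmat{-1}001$. It therefore acts on $C_J(D,\varphi)$ by $\mathrm{sign}(D_0)=-1$.

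Fix an isomorphism $\C\cong\bar\Q_p$. Let $\pi$ be the representation of $G(\A)$ attached to a weight two newform $f$ unramified outside $Np$. The $\pi$-part of $\varinjlim H_1(X_J,\C)$ is $\rho_\pi\otimes\pi^\infty$, where $\rho_\pi$ is the Galois representation of $f$ and $\pi^\infty$ is the finite part of $\pi$. The $\pi$-part of $\varinjlim\mathrm{Pic}(X_J)\otimes\C$ is $\MW_\pi\otimes\pi^\infty$ for a finite-dimensional space $\MW_\pi$. Kummer theory gives an injection $\kappa:\MW_\pi\to H^1(\Q,\rho_\pi)$. After choosing a basis of the $(-1)$-eigenline of complex conjugation on $\rho_\pi$, we obtain
\[
Z(D,\varphi)_\pi\in\MW_\pi\otimes\pi^\infty,\qquad C(D,\varphi)_\pi\in\pi^\infty .
\]

Let $V_1$ and $V_2$ denote $V$ with the quadratic forms $-\disc/4N$ and $-\disc/4ND_0$, of signatures $(1,2)$ and $(2,1)$. Put $\pi_1=\pi$ and $\pi_2=\pi\otimes\chi_0$. We use the following known results.

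\begin{enumerate}
\item[(T1)] Replace $\varphi^{(i)}$ by an arbitrary Schwartz function on $V_i(\A_f)$. The generating series $\sum_DZ(D,\cdot)_\pi\, q^{|D|/4N}$ and $\sum_DC(D,\cdot)_\pi\, q^{|D|/4N}$ are cusp forms of weight $3/2$. They depend equivariantly on the Schwartz function, for the Weil representations of $\Mp_2(\A_f)$ attached to $V_1$ and $V_2$ respectively. See \cite{Bor,YZZ} for the first and \cite{Sh,KM} for the second.
\item[(T2)] The coinvariants $(\mathcal S(V_i(\Q_\ell))\otimes\pi_{i,\ell}^\vee)_{G(\Q_\ell)}$ have irreducible maximal semisimple quotient $\sigma_{i,\ell}$. If $\pi_{i,\ell}$ is the principal series of a unitary character $\mu$, then $\sigma_{i,\ell}$ is the genuine principal series of $\mu\chi_{V_i}$, where $\chi_{V_i}$ is the discriminant character \cite{Wa1,Wa2,GS}.
\item[(T3)] The genuine cuspidal spectrum of $\Mp_2$ has multiplicity one \cite{Wa1,Wa2}.
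\end{enumerate}

For new vectors, the next proposition is the theorem of \cite{GKZ,Bor}. The general case is the usual multiplicity one argument.

\begin{proposition}\label{classical}
Suppose that $C(D,\varphi)_\pi\neq0$ for some $(D,\varphi)$. Then there is $P_\pi\in\MW_\pi$ such that $Z(D,\varphi)_\pi=P_\pi\otimes C(D,\varphi)_\pi$ for all $(D,\varphi)$.
\end{proposition}

\begin{proof}
For $\ell\in S$, multiplication by $\delta_\ell$ is a $G(\Q_\ell)$-equivariant isometry $V_1\to V_2$, and $\chi_{0,\ell}=1$. This identifies $\sigma_{1,\ell}$ with $\sigma_{2,\ell}$. For $\ell\notin S$ they are the same unramified principal series, because $\chi_{V_2}=\chi_{V_1}\chi_0$. Write $\sigma=\sigma_S\otimes\sigma^S$ for the common restricted tensor product.

Pair the two series in (T1) with a vector of $(\pi^\infty)^\vee$, and pair the first one also with a linear form $\alpha$ on $\MW_\pi$. Since the space of cusp forms is semisimple, the resulting maps factor through equivariant maps $A_\alpha$ and $B$ from $\sigma$ to the cusp forms of weight $3/2$. By hypothesis $B\neq0$. By (T3), $A_\alpha$ is a multiple of $B$.

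Let $v\in\pi_S^\vee$, and let $v^0$ be the spherical vector outside $S$. The image of $\varphi^{(i)}\otimes v\otimes v^0$ in $\sigma$ has the form $\theta(\varphi,v)\otimes\beta_i$. Here $\theta(\varphi,v)\in\sigma_S$ is independent of $i$, and $\beta_i\in\sigma^S$ is independent of $(\varphi,v)$. We claim that both $\beta_i$ are spherical. Only $\mathrm{gen}_\ell$ needs an argument.

For $\ell\mid D_0$, the lattice $V(\Z_\ell)$ is dual to $\ell V(\Z_\ell)$ in $V_2$. So the functions on $V(\F_\ell)$ form an $\SL_2(\Z_\ell)$-stable space. The non-zero isotropic vectors form the only $G(\F_\ell)$-orbit on whose stabiliser $\chi_{0,\ell}\circ\det$ is trivial. Hence $\mathrm{gen}_\ell$ spans the $\chi_{0,\ell}\circ\det$-eigenspace, and $\SL_2(\Z_\ell)$ acts on it by a character. This character is trivial on upper unipotent matrices, because the quadratic form is integral on the support of $\mathrm{gen}_\ell$. It is therefore trivial, and the claim follows.

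The hypothesis gives $\beta_2\neq0$, so $\beta_1$ is a multiple of $\beta_2$. Thus $\alpha(Z(D,\varphi)_\pi)$ is a multiple of $C(D,\varphi)_\pi$, by a scalar which depends only on $\alpha$ and is linear in it. This defines $P_\pi$.
\end{proof}

We also need one explicit case. Suppose that $f$ has level $Np^n$ and root number $-1$. Let $\varphi_0$ be the characteristic function of the integral forms with $Np^n\mid a$ and $b\equiv\delta\bmod 2Np^n$. On $X_0(Np^n)$, the divisor $Z(D_0,\varphi_0)$ is the classical Heegner divisor plus its conjugate. The forms occurring in $C(D_0,\varphi_0)$ are represented by $[0,D_0,c]$ with $c\bmod D_0$ \cite[\S I.1]{GKZ}, so this cycle is $\pm\sum_c\chi_0(c)\{-c/D_0,\infty\}$. Birch's formula and the Gross--Zagier theorem \cite{GZ} give
\begin{equation}\label{Lvalues}
\begin{aligned}
C(D_0,\varphi_0)_\pi\neq0&\iff L(f,\chi_0,1)\neq0,\\
Z(D_0,\varphi_0)_\pi\neq0&\iff L'(f,1)L(f,\chi_0,1)\neq0 .
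\end{aligned}
\end{equation}
For given $f$, there are infinitely many $D_0$, split at all primes of $S$, with $L(f,\chi_0,1)\neq0$ \cite{FH}.

\section{Completed homology and tori}

In this section we construct the modules $\Lambda_d$ and compute their rank.

\subsection{The Hecke algebra}
Put $G_p=G(\Q_p)$ and $K=G(\Z_p)$, and let $K^p$ be the tame level $\Gamma_0(N)$. Let $W$ be the involution with component $\smallmat01{-N}0$ at the primes dividing $N$ and $1$ elsewhere. For compact open $U\subset G_p$ put
\[
M_U=H_1(X_{UK^p},\cO)_\m,\qquad M=\varprojlim_UM_U .
\]
Since $\bar\rho$ is irreducible, localisation at $\m$ kills $H_0$ and the contribution of the cusps. Moreover finite subgroups of $G(\Q)$ have order prime to $p$. It follows as usual that $M$ is a finitely generated projective $\cO[\![U]\!]$-module with coinvariants $M_U$; cf.\ \cite[\S7]{CEG}.

The ring $\h$ is reduced and acts faithfully on $M$. It is a quotient of the universal deformation ring $R^{\rm univ}$ of $\bar\rho$ with cyclotomic determinant. The map $\h[\cG]\to\mathrm{End}(\T)$ is surjective. Its kernel kills $M$, because each $M_U$ is a lattice in a sum of specialisations of $\T$. By Morita equivalence, every $\h[\cG]$-subquotient of $M$ is canonically of the form $\T\otimes_\h\Lambda$.

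A \emph{weight two point} is a point $y$ attached to a weight two newform $f_y$; we write $\pi$ for its automorphic representation. Let $\Sigma$ be the set of weight two points such that $\pi_p$ is the principal series of a character $\mu$ with $\mu^2$ ramified, and $\mu(-1)$ is an eigenvalue of $W$ on $(\pi^\infty)^{K^p}$. The local root number of such a $\pi_p$ is $\mu(-1)$. So if $y\in\Sigma$ and $f_y$ has tame level exactly $N$, then $f_y$ has root number $-1$. The weight two points of smaller tame level lie in a closed subset which does not contain $\mathrm{Spec}(\cR)$.

The following is a version with signs of the density arguments of \cite[\S2]{CDP}.

\begin{lemma}\label{density}
The set $\Sigma$ is Zariski dense in $\mathrm{Spec}(\h)$.
\end{lemma}

\begin{proof}
Let $\tau\in\h$ vanish on $\Sigma$, and fix $\epsilon=\pm1$. We show that $\tau$ kills $M^{W=\epsilon}$. Write this module as a summand of a free $\cO[\![K]\!]$-module and extend $\tau$ by zero. Then $\tau$ is given by a matrix of measures on $K$.

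For a character $\mu$ of $\Z_p^\times$ of conductor $p^c$, with $c\geq2$ and $\mu(-1)=\epsilon$, let $V_\mu$ be the induction to $K$ of the character $\mu(g_{22}/g_{11})$ of $K_0(p^c)$. This self-dual type occurs only in principal series of inertial type $\mu\oplus\mu^{-1}$ \cite{He}. So $\h$ acts semisimply on $M^{W=\epsilon}\otimes_{\cO[\![K]\!]}V_\mu$ through points of $\Sigma$. Hence each entry of our matrix kills every $V_\mu$. Let $\nu$ be the restriction to $I=K_0(p)$ of a $K$-translate of an entry. It suffices to prove that $\nu=0$.

Put $F(g)=g_{22}^2/\det g$. The function $1_I\cdot\mu(F)$ lies in $V_\mu$, so
\[
\int_I\mu(F(hgh'))\,d\nu(g)=0\qquad(h,h'\in I).
\]
By Weierstrass preparation, the same holds for every continuous character of parity $\epsilon$. Take $h=\smallmat10\alpha1$ and $h'=\smallmat1\beta01$. For all $j\geq0$ with $(-1)^j=\epsilon$ we get
\[
\int_I\Xi^j\,d\nu=0,\qquad \Xi(g)=\frac{(g_{11}\alpha\beta+g_{12}\alpha+g_{21}\beta+g_{22})^2}{\det g}.
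\]
This is a polynomial identity in $\alpha$ and $\beta$. It therefore holds for $\alpha,\beta\in\C_p$ algebraically independent over $\Q_p$. For such a choice, $\Xi$ has no zero on $I$ and $\Xi^2$ is injective on $I$. By Kaplansky's $p$-adic Stone--Weierstrass theorem, the functions $\Xi^j$ with $(-1)^j=\epsilon$ span a dense subspace of $C(I,\C_p)$. Hence $\nu=0$.
\end{proof}

For a character $\chi$ of $\Q_p^\times$, let $I(\chi)$ be the unnormalised induction to $G_p$ of $\smallmat a*01\mapsto\chi(a)$. We use smooth induction in characteristic $p$ and continuous induction in characteristic $0$. Let $\omega$ be the mod $p$ cyclotomic character. If $\bar\rho|_{G_{\Q_p}}$ is absolutely irreducible, let $\bar\pi$ be the corresponding supersingular representation. Otherwise its semisimplification is $\chi\oplus\chi^{-1}\omega$, and we put $\bar\pi=I(\chi)\oplus I(\chi^{-1}\omega)$.

By local-global compatibility \cite[\S6.3]{Pan}, the Pontryagin dual of $M$ lies in the block of $\bar\pi$, and the centre of this block acts through $\h$. The results of Pa\v sk\=unas \cite[Thm.~1.1 and \S1.1]{Pas} then give the following.

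\begin{enumerate}
\item[(P1)] There is a faithful exact functor $\mathbf m$ from the dual category of the block to compact $\cO$-modules, such that an object has finite length if and only if its image is finite. The $\h$-module $\mathbf m(M)$ is finitely generated.
\item[(P2)] Let $y$ have characteristic $0$. Then $M\otimes_\h k(y)$ is dual to an admissible unitary Banach representation $\Pi_y$ of finite length, described as follows after a finite extension of scalars. If $\rho_y|_{G_{\Q_p}}$ is absolutely irreducible, $\Pi_y$ is a direct sum of copies of the corresponding irreducible representation $\Pi$, and the reduction of $\Pi$ has the same semisimplification as $\bar\pi$. If $\rho_y|_{G_{\Q_p}}$ has constituents $\psi_1,\psi_2$, the constituents of $\Pi_y$ are among those of $I(\psi_1)$ and $I(\psi_2)$.
\end{enumerate}

The next argument is of the kind used in \cite{GN}.

\begin{lemma}\label{depth}
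The $\h$-module $\mathbf m(M)$ has depth at least $3$. In particular $\dim\cR\geq3$.
\end{lemma}

\begin{proof}
Consider the Koszul complex of $M$ on generators $u_1,\dots,u_n$ of $\m$. By (P1), its homology modules $H_j$ have finite length as representations of $G_p$. Irreducible representations in the block have Gelfand--Kirillov dimension at most one \cite{Mo1}. Let $K_1$ be the first congruence subgroup of $K$. The ring $\cO[\![K_1]\!]$ is Auslander regular of dimension $4$, so $\mathrm{Ext}^i(H_j,\cO[\![K_1]\!])=0$ for $i\leq2$. By dimension shifting, a non-zero $H_j$ cannot embed in a finitely generated module of projective dimension at most $2$.

Let $j$ be maximal with $H_j\neq0$. Then $H_j$ embeds in the cokernel of the differential arriving in degree $j$, which has projective dimension at most $n-j$. So $n-j\geq3$. As $\mathbf m$ is faithful and exact, $n-j$ is the depth of $\mathbf m(M)$. Finally $\mathbf m(M)$ is a faithful $\h$-module, so the minimal primes of $\h$ are associated to it.
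\end{proof}

\subsection{Restriction to tori}\label{tori}
Represent the classes $d$ by elements of valuation $0$ or $1$, the trivial class by $1$. Put $\xi_1=\smallmat100{-1}$ and $\xi_d=\smallmat01d0$ for $d\neq1$, so that $\disc\xi_d=d$. Fix $d$ and write $\xi=\xi_d$. Let $T\subset G_p$ be the stabiliser of $\xi$ and $T^0$ its maximal compact subgroup. Choose an involution $w\in K$ with $w\xi w^{-1}=-\xi$.

Put $e=1$ if $d=1$ and $e=0$ otherwise. Since $p\geq5$, the group $T^0$ is the product of a group $\gamma^{\Z_p}\cong\Z_p$ and a finite group $T'$ of order prime to $p$. If $e=0$ then $T=T^0$. If $e=1$ then $T=T^0\times t^\Z$, where $t=\smallmat p001$. Let $\Delta\cong T'\times\Z^{e+1}$ be the dense subgroup generated by $T'$, by $\gamma$ and, if $e=1$, by $t$. We use its homology and cohomology as a discrete group. They are computed by Koszul complexes and carry an action of $w$. Put
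\[
\EP^\pm(\tau)=\sum_i(-1)^{i-e}\dim H^i(\Delta,\tau)^{w=\pm1}.
\]

\begin{lemma}\label{modp}
Every constituent of $\bar\pi$ has finite $\Delta$-cohomology, and $\EP^+(\bar\pi)=\EP^-(\bar\pi)=1$. The cohomology of a supersingular representation is concentrated in degree $e$. So is that of $I(\chi)$, unless $e=1$ and $\chi=1$.
\end{lemma}

\begin{proof}
The torus acts simply transitively on an open subset of $\mathbb P^1(\Q_p)$, whose complement has $2e$ points. The sections of $I(\chi)$ supported there form a copy of $C_c^\infty(T,\F)$, whose cohomology is a line in degree $e$. An element of $wT$ fixing a point of the open orbit is an involution in a Borel subgroup, and acts on the fibre by $\chi(-1)$. So $w$ acts on this line by $(-1)^e\chi(-1)$.

If $e=1$, the quotient of $I(\chi)$ by these sections is $\chi\oplus\chi^{-1}$, and $w$ exchanges the summands. The cohomology of the quotient vanishes if $\chi\neq1$, and it always contributes $0$ to $\EP^\pm$. Since $\omega(-1)=-1$, this proves the assertions on principal series. Finiteness is clear for characters, and follows for twists of the Steinberg representation.

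By Breuil's classification and intertwining isomorphisms \cite{Br}, a supersingular representation of $G_p$ is the cokernel of the injective Hecke operator $\mathsf H$ on
\[
\mathcal C=\text{c-Ind}_K^{G_p}\bigl(\mathrm{Sym}^{2j}\F^2\otimes\det{}^{-j}\bigr),\qquad 0\leq j\leq\tfrac{p-1}2 .
\]
View $\mathcal C$ as a space of finitely supported sections on the Bruhat--Tits tree. The fibre at a vertex $v=[L]$ consists of the forms of degree $2j$ on $L/pL$. The component of $\mathsf H$ from $v$ to a neighbour is evaluation on the corresponding line of $L/pL$, followed by an injection.

Let $S_n$ be the set of vertices at which $p^n\xi$ is integral and non-zero modulo $p$. For $v\in S_n$, let $\bar\xi_v$ be its reduction, a quadratic form on $L/pL$. The sets $S_n$, $n\geq0$, are the $T$-orbits of vertices, and $S_n$ consists of the vertices at distance $n$ from $S_0$. The neighbours of $v$ in $S_{n+1}$ correspond to the lines on which $\bar\xi_v\neq0$.

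The stabiliser of $v$ in $T$ acts on the fibre through the centraliser of $\bar\xi_v$ in $G(\F_p)$, which is a maximal torus or a unipotent group. As $2j\leq p-1$, its invariants are spanned by $\bar\xi_v^{\,j}$. Let $f_n$ be the section supported on $S_n$ with these values. Then $wf_n=(-1)^jf_n$. For $j>0$ we have $\mathsf Hf_n=c_nf_{n+1}$ with $c_n\neq0$. For $j=0$ the same holds, except for additional multiples of $f_0$ when $n\leq1$; indeed a vertex outside $S_0$ has exactly $p$ outward neighbours. Thus on both $\bigoplus\F f_n$ and $\prod\F f_n$, the operator $\mathsf H$ is injective with cokernel spanned by $f_0$.

If $e=1$, then $t$ acts freely on the vertices. So in both cases $\mathcal C$ has cohomology only in degrees $e$ and $e+1$. The group $H^e$ is $\bigoplus\F f_n$, with the action of $w$ multiplied by $(-1)^e$. The group $H^{e+1}$ is $\mathcal C_\Delta$, with the action of $w$ multiplied by $(-1)^{e+1}$. The fibres are self-dual, so the dual of $\mathcal C_\Delta$ is $\prod\F f_n$. The transpose of $\mathsf H$ is a non-zero multiple of $\mathsf H$, since an equivariant operator supported at distance one is unique up to a scalar. Hence $\mathsf H$ is surjective on $H^{e+1}$ with one-dimensional kernel.

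The long exact sequence now shows that $\mathcal C/\mathsf H\mathcal C$ has cohomology only in degree $e$. There it has dimension two, and $w$ has eigenvalues $(-1)^{j+e}$ and $(-1)^{j+e+1}$.
\end{proof}

\begin{lemma}\label{noforms}
If $y$ is not exceptional, then $H_{e+1}(\Delta,M\otimes_\h k(y))=0$.
\end{lemma}

\begin{proof}
This group is the space of $T$-invariants. Suppose first that $\m$ is not exceptional. By Lemma \ref{modp}, no constituent of $\bar\pi$ has a non-zero $T$-invariant linear form. The result follows by d\'evissage and reduction modulo $\varpi$.

Suppose now that $\m$ is exceptional, so that $y$ has characteristic $0$. We must show that no constituent of $\Pi_y$ has a non-zero continuous $T$-invariant form. If $\rho_y|_{G_{\Q_p}}$ is reducible, the constituents are irreducible inductions $I(\psi)$ with $\psi^2\neq1$. Filter $I(\psi)$ by $T$-orbits as above. There is no invariant form, because $T^0$ has no non-zero bounded Haar measure and $\psi\neq1$.

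It remains to treat the representation $\Pi$ of (P2). If $e=1$, the $t$-invariants of its dual are isomorphic to $H^1_{\rm Iw}(\Q_p,\rho_y)$, with $T^0$ acting through the cyclotomic Galois group \cite{Col,CD}. This module is torsion-free over the Iwasawa algebra, since $\rho_y|_{G_{\Q_p}}$ is absolutely irreducible. So it has no $T^0$-invariants.

Finally let $e=0$, and let $l\neq0$ be an invariant form on $\Pi$. The closed $\cO[G_p]$-span of $l$ is dual to an invariant lattice $\Theta\subset\Pi$. The reduction of $l$ is non-zero on every non-zero subrepresentation of $\Theta/\varpi$. The constituents of $\Theta/\varpi$ are $\eta\circ\det$, $\mathrm{St}\otimes\eta$ and $I(\eta\omega)$, each occurring once, where $\eta^2=1$. The last two have no invariant form, so the socle is $\eta\circ\det$. There are no extensions between the last two, and $I(\eta)$ is the only non-split extension of $\mathrm{St}\otimes\eta$ by $\eta\circ\det$ \cite[\S10.1]{Pas}. Hence $\Theta/\varpi$ contains $I(\eta)$. But $I(\eta)$ has no invariant form by Lemma \ref{modp}, a contradiction.
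\end{proof}

\subsection{The modules $\Lambda_d$}
Let $M_{T^0}=\varprojlim_{U\supset T^0}M_U$ be the module of coinvariants, and put $\mathcal M=(M_{T^0})^{T}$. Define $\Lambda_d$ by
\[
\mathcal M^{wW=1}=\T\otimes_\h\Lambda_d .
\]
The following proposition contains Theorem \ref{thmA}(1).

\begin{proposition}\label{rank}
\begin{enumerate}
\item We have $H_e(\Delta,M)=\mathcal M$, and $H_i(\Delta,M)=0$ for $i\neq e$.
\item The $\h$-module $\Lambda_d$ is finitely generated, and $\dim_\cK\Lambda_d\otimes\cK=1$.
\item If $y$ is unobstructed, then $\h_y=R^{\rm univ}_y$ is regular. If moreover $y$ is not exceptional, then $\Lambda_{d,y}$ is free.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) As $M$ is projective over $\cO[\![U]\!]$ for $U\supset T^0$, the operator $\gamma-1$ is injective on it. This settles the case $e=0$. For $e=1$ it remains to see that $M_T=0$. A smooth vector fixed by $T$ is fixed by both unipotent subgroups, hence by $G_p$. By Ihara's lemma \cite{Ri}, $H^1(X_0(N),\F)_\m$ contains no non-zero $G_p$-invariant class. So the Pontryagin dual of $M$ has no $T$-invariants. Note that the identification in (1) multiplies the action of $w$ by $(-1)^e$.

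(2) By (1), the $\Delta$-hyperhomology in degree $e$ of the Koszul complex of Lemma \ref{depth} is $\mathcal M/\m\mathcal M$. The homology of that complex has finite length, so its hyperhomology is finite by Lemma \ref{modp}. As $\mathcal M$ is compact, it is finitely generated by Nakayama's lemma.

Let $y$ be a point such that $\h_y$ is regular and $\mathbf m(M)_y$ is free. Form the Koszul complex of $M$ on elements of $\h$ giving a regular system of parameters at $y$. By (P1), its higher homology is killed by an element of $\h$ which is a unit at $y$. Its localisation at $y$ is therefore a resolution of $M\otimes k(y)$. Taking $\Delta$-homology and using (1), we obtain
\begin{equation}\label{tor}
\mathrm{Tor}_i^{\h_y}(\mathcal M_y,k(y))=H_{e+i}(\Delta,M\otimes k(y))\qquad(i\in\Z).
\end{equation}

We choose $y$ as follows. Suppose that $y\in\Sigma$ and that $\rho_y|_{G_{\Q_p}}$ is not absolutely irreducible. By local-global compatibility, a twist of $f_y$ by a character of $p$-power conductor is then ordinary. So $\rho_y$ is a specialisation of a critical twist of one of finitely many Hida families. Their coefficient rings have dimension $2$. They are finite over $R^{\rm univ}$, because the restriction to inertia at $p$ involves the critical character. Such points therefore lie in a closed subset of dimension at most $2$.

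By Lemmas \ref{density} and \ref{depth} and generic freeness, we can thus find $y\in\Sigma$ on $\cR$ with these properties: $f_y$ has tame level $N$, the representation $\rho_y|_{G_{\Q_p}}$ is absolutely irreducible, $\h_y$ is regular, and $\mathbf m(M)_y$ and $\mathcal M_y$ are free.

Write $\Pi_y=\Pi^{\oplus m}$, with each summand inside an eigenspace of $W$. The smooth vectors of $\Pi_y$ form the representation $\pi_p^{\oplus2}$, of length two, so $1\leq m\leq2$. By \eqref{tor}, the homology of the dual of $\Pi$ is concentrated in degree $e$. Its Euler characteristics can be computed on the reduction of a lattice. By (P2) and Lemma \ref{modp}, each eigenvalue of $w$ therefore occurs once in this homology. Hence $\T\otimes\Lambda_d\otimes k(y)$ has dimension $m$. This dimension is even, so $m=2$ and $\Lambda_{d,y}$ has rank one.

(3) Let $y$ be unobstructed. The global Euler characteristic formula shows that $R^{\rm univ}\cong\cO[\![X_1,X_2]\!]$ if $y=\m$, and that $R^{\rm univ}_y$ is regular of dimension $2$ otherwise. By Lemma \ref{depth}, $\mathbf m(M)_y$ has depth at least $3$ in the first case and at least $2$ in the second. It is therefore free and non-zero over $R_y^{\rm univ}$, and $\h_y=R^{\rm univ}_y$. If $y$ is not exceptional, \eqref{tor} and Lemma \ref{noforms} give $\mathrm{Tor}_1(\mathcal M_y,k(y))=0$. So $\mathcal M_y$ is free, and so is its summand $\Lambda_{d,y}$.
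\end{proof}

\section{Universal Heegner points and Jacobi forms}

\subsection{Construction of the classes}
Fix a basis $v^+,v^-$ of $\T$ on which complex conjugation acts by $+1$ and $-1$. Galois cohomology of $\T$ is computed by a perfect complex, compatibly with base change \cite{Nek}. As $H^0(\Q,\bar\rho)=0$, this complex can be taken to be $\h^{n_1}\to\h^{n_2}$ in degrees $1$ and $2$. Thus
\begin{equation}\label{H1}
H^1(\Q,\T\otimes_\h\Lambda)=\ker(\Lambda^{n_1}\to\Lambda^{n_2}),
\end{equation}
functorially in the finitely generated $\h$-module $\Lambda$. We use the same notation after localising $\Lambda$.

Let $\mathfrak S\subset\Z_p^\times$ be a compact open set of representatives for $\Z_p^\times/\{\pm1\}$. Given an index pair $(D,r)$, write $D=s_D^2d$ with $s_D\in p^k\mathfrak S$. We normalise $\delta_p=s_{D_0}$. Let $L_r\subset\prod_{\ell\mid2N}V(\Q_\ell)$ be the set of integral forms with $N\mid a$ and $b\equiv r\bmod2N$. It is stable under $K^p$, and $WL_r=-L_r$. For compact open $U\supset T^0$, let $\varphi_U$ be the characteristic function of the compact open set $L_r\times p^k\mathfrak S\cdot U\xi$. Put
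\[
Z_U(D,r)=Z_{UK^p}(D,\varphi_U),\qquad C_U(D,r)=C_{UK^p}(D,\varphi_U).
\]
These have coefficients in $\Z[1/6]$. After localisation at $\m$, the first has degree zero on each component and has a Kummer class in $H^1(\Q,M_U)$. The second gives an element of $M_U$.

The condition at $p$ in the sum defining $Z_U(D,r)$ is $g_p^{-1}x\in Us_D\xi$. Since $U\cap T=T^0$, we have
\[
\{g_p:g_p^{-1}x\in Us_D\xi\}/U=\{g_p:g_p^{-1}x=s_D\xi\}/T^0,
\]
and this set is independent of $U$. The same applies to $C_U(D,r)$, with $\delta_ps_D$ in place of $s_D$. So both systems are compatible under push-forward. They define elements of $H^1(\Q,M_{T^0})$ and of $M_{T^0}$.

These elements are fixed by $T$, because $T$ fixes $\xi$. They are fixed by $wW$, which replaces $\varphi_U(x)$ by $\varphi_{wUw}(-x)$. If $e=1$, then $t-1$ is surjective on $M_{T^0}$ by Proposition \ref{rank}(1). Since $H^0(\Q,M_{T^0})=0$, it follows that $H^1(\Q,M_{T^0})^T=H^1(\Q,\mathcal M)$. We have therefore obtained elements
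\[
\cZ_{D,r}\in H^1(\Q,\T\otimes\Lambda_d),\qquad v^-\otimes\cL_{D,r}\in\T\otimes\Lambda_d .
\]
The second has this shape because complex conjugation acts on it by $-1$. As $\chi_0(p)=1$, the substitution $x\mapsto px$ shows that both are unchanged when $(D,r)$ is replaced by $(p^2D,pr)$.

\subsection{The Jacobi form}

\begin{definition}\label{defJ}
Let $\Lambda$ be a compact $\cO$-module. A series in $q$ and $\zeta^{\pm1}$ with coefficients in $\Lambda$ is a \emph{$p$-adic Jacobi cusp form of index $N$} if, modulo each open submodule, it is a finite sum $\sum\lambda_i\phi_i$. Here $\lambda_i\in\Lambda$, and the $\phi_i$ are Jacobi cusp forms of weight $2$ and index $N$ on some $\Gamma(p^j)$, with coefficients in $\cO$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
By compactness, each open submodule of $\T\otimes\Lambda_d$ contains the kernel of the map to some $M_U$. Fix such a $U$. All terms of $\mathbb S_d$ are defined by the same test function at $p$, which is fixed by a congruence subgroup of $\SL_2(\Z_p)$. Away from $p$, the test functions indexed by $r\bmod2N$ span the Weil representation attached to $(\Z/2N\Z,-r^2/4N)$. Here we use the invariance of $\mathrm{gen}_\ell$ shown in the proof of Proposition \ref{classical}.

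By (T1) and the theta decomposition \cite[\S5]{EZ}, the cuspidal part of $\sum C_U(D,r)q^n\zeta^r$ is a Jacobi cusp form of weight $2$ and index $N$ on some $\Gamma(p^j)$, with values in $H_1(X_{UK^p},\Q)$. After localisation at $\m$, its coefficients lie in the image of $\T\otimes\Lambda_d$ in $M_U$. Expanding in an $\cO$-basis of this image gives the required forms $\phi_i$.
\end{proof}

\subsection{Specialisation in weight two}
Let $y$ be a weight two point, with an embedding $k(y)\subset\bar\Q_p$. Identify $\rho_\pi$ with $\rho_y\otimes\bar\Q_p$, and use $v^-$ as the basis chosen in Section \ref{sec2}. For $U\supset T^0$, the projection to $M_U$ induces a map
\[
\spe_{y,U}:\Lambda_d\otimes_{\h,y}\bar\Q_p\longrightarrow(\pi^\infty)^{UK^p}.
\]
By construction,
\begin{equation}\label{sp}
\spe_{y,U}(\cL_{D,r})=C_U(D,r)_\pi,\qquad \spe_{y,U}(\cZ_{D,r})=(\kappa\otimes1)\,Z_U(D,r)_\pi .
\end{equation}
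For $(D,r)=(D_0,r_0)$ and $U=K_0(p^n)$, the cycles on the right are those of \eqref{Lvalues}. Indeed $K_0(p^n)$ acts transitively on the forms over $\Z_p$ of discriminant $D_0$ with $p^n\mid a$ and $b\equiv\delta_p\bmod p^n$.

\begin{lemma}\label{nonzero}
Suppose that $f_y$ has level $Np^n$ and root number $-1$. If $d=1$, then $\spe_{y,U}\neq0$ for $U=K_0(p^n)$. If $d\neq1$ and $y\in\Sigma$, then $\spe_{y,U}\neq0$ for some $U$.
\end{lemma}

\begin{proof}
The map $\spe_{y,U}$ does not depend on $D_0$. For $d=1$ we may therefore choose $D_0$ with $L(f_y,\chi_0,1)\neq0$ and apply \eqref{Lvalues}.

Let $d\neq1$, and let $\pi_p$ be the principal series of $\mu$. The compact group $T$ acts simply transitively on $\mathbb P^1(\Q_p)$. So $\pi_p$ has a non-zero $T$-fixed vector, on which $w$ acts by $\mu(-1)$. By the definition of $\Sigma$, there is then a non-zero $wW$-invariant vector in $(\pi^\infty)^{UK^p}$ for any small enough $U\supset T$ normalised by $w$. Since $\mathcal M=M_T$ surjects onto $M_U$, the result follows.
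\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(3)]
Choose $y\in\Sigma$ of tame level $N$ which lies on no branch other than $\cR$, and such that $\Lambda_{1,y}$ is free. If $L(f_y,\chi_0,1)\neq0$, then $\cL_{D_0,r_0}$ is non-zero at $y$ by \eqref{Lvalues} and \eqref{sp}. It is then non-zero in $\Lambda_1\otimes\cK$. There are infinitely many such $D_0$.
\end{proof}

\section{The universal GKZ Theorem}

\subsection{The main result}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmA}, there is $u\in\h$, non-zero in $\cR$, with the following properties:
\begin{itemize}
\item $\h[1/u]=\cR[1/u]$, and all weight two points of this ring have tame level $N$;
\item each of the four modules $\Lambda_d[1/u]$ is free of rank one;
\item $\cL_{D_0,r_0}$ generates $\Lambda_1[1/u]$.
\end{itemize}
Define $\Phi\in H^1(\Q,\T\otimes\cR[1/u])$ by $\cZ_{D_0,r_0}=\Phi\otimes\cL_{D_0,r_0}$. No other choice is possible.

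Let $y\in\Sigma$ with $u(y)\neq0$. The fibres of the $\Lambda_d$ at $y$ are lines, so the non-zero maps of Lemma \ref{nonzero} are injective. In particular $C_U(D_0,r_0)_\pi\neq0$ for $U=K_0(p^n)$, where $Np^n$ is the level of $f_y$. Hence Proposition \ref{classical} applies to $\pi$. Applied to $(D_0,r_0)$, it gives $\Phi(y)=\kappa(P_\pi)$ by \eqref{sp}.

Now let $(D,r)$ be any index pair, of class $d$, and take $U$ as in Lemma \ref{nonzero}. By \eqref{sp} and Proposition \ref{classical},
\[
\spe_{y,U}(\cZ_{D,r})=\kappa(P_\pi)\otimes C_U(D,r)_\pi=\spe_{y,U}(\Phi\otimes\cL_{D,r}).
\]
So $\cZ_{D,r}-\Phi\otimes\cL_{D,r}$ vanishes at $y$. By \eqref{H1}, this difference is an element of the free module $\Lambda_d[1/u]^{n_1}$ over the domain $\cR[1/u]$. It vanishes on a Zariski dense set by Lemma \ref{density}, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{rank}, $\h_y$ is regular. It is therefore a factorial domain with fraction field $\cK$, and reflexive modules of rank one over it are free. Together with Proposition \ref{rank}, this proves the assertions on $\h_y$ and $\Lambda_{d,y}$.

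Let $\lambda$ be a greatest common divisor of all the $\cL_{D,r}\in\h_y$. Put $c_{D,r}=\cL_{D,r}/\lambda$ and $\Phi_y=\lambda\Phi\in\cK^{n_1}$. By Theorem \ref{thmB}, we have $c_{D,r}\Phi_y=\cZ_{D,r}\in\h_y^{n_1}$ for all $(D,r)$. The $c_{D,r}$ have no common factor, so $\Phi_y\in\h_y^{n_1}$. By \eqref{H1}, $\Phi_y$ lies in $H^1(\Q,\T)\otimes\h_y$.
\end{proof}

\subsection{Non-vanishing and other specialisations}

\begin{proof}[Proof of Corollary \ref{corD}]
Suppose that $\Phi\neq0$. Outside a proper closed subset we have $u(y)\neq0$ and $\Phi(y)\neq0$, hence $\cZ_{D_0,r_0}(y)\neq0$. Let $y$ be such a point of weight two and root number $-1$, with $f_y$ of level $Np^n$. By Lemma \ref{nonzero} and \eqref{sp}, we have $Z_{K_0(p^n)}(D_0,r_0)_\pi\neq0$. So $L'(f_y,1)\neq0$ by \eqref{Lvalues}.

Conversely, let $y$ be a weight two point such that $\h_y=\cR_y$, the module $\Lambda_{1,y}$ is free, and $f_y$ has level $Np^n$ and analytic rank one. If derivatives are generically non-zero, such a point exists by Lemma \ref{density}. The point in the last assertion of the corollary has these properties by Proposition \ref{rank}. Choose an index pair $(D_1,r_1)$, with $D_1$ fundamental and split at $S$, such that $L(f_y,\chi_{D_1},1)\neq0$. By \eqref{Lvalues}, \eqref{sp} and the injectivity of $\kappa$, the class $\cZ_{D_1,r_1}$ is non-zero at $y$. It lies in the free module $\Lambda_{1,y}^{n_1}$, so it is non-zero over $\cK$. Theorem \ref{thmB} gives $\Phi\neq0$.
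\end{proof}

\begin{remark}
In \cite{LN}, the class $\Phi^{\text{\'et}}$ satisfies Greenberg's local condition at $p$. There is a substitute here when $H^0(\Q_p,\bar\rho)=0$. By \cite[\S1.2]{BKNO}, $H^1(\Q_p,\T\otimes\cR)$ is then the sum of two lines, compatibly with base change. At a weight two point, the Bloch--Kato subspace is one of them, selected by the local root number. One value of this root number occurs on a subset of $\Sigma$ which is dense in $\mathrm{Spec}(\cR[1/u])$, and there $\Phi(y)=\kappa(P_\pi)$ is a Kummer class. Hence the localisation of $\Phi$ at $p$ lies in one of the two lines, tensored with $\cK$.
\end{remark}

\begin{remark}\label{remLN}
We indicate how the objects of \cite{LN} arise from ours; this is not used above. Let $p\nmid D$, so that $T^0\subset K$, and let $\mathcal V_k$ be the $K$-module of binary forms of degree $2k-2$ over $\cO$. The $T$-fixed vector $\xi^{k-1}$ defines a map
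\[
M_{T^0}\longrightarrow M\otimes_{\cO[\![K]\!]}\mathcal V_k=H_1(Y_0(N),\mathcal V_k)_\m .
\]
It sends $(\delta_ps_D)^{k-1}v^-\otimes\cL_{D,r}$ to the sum of the cycles $c_Q\otimes Q^{k-1}$, weighted by the genus character. Pairing this sum with a newform $f$ of weight $2k$ and level $N$ gives the Fourier--Jacobi coefficient $c_f(n,r)$ of \cite{LN}, up to normalisation. The same map sends $s_D^{k-1}\cZ_{D,r}$ to the class of $\sum z_Q\otimes Q^{k-1}$, which is the \'etale Abel--Jacobi image of a Heegner cycle.

At the point of $f$, Theorem \ref{thmC} thus becomes the proportionality between these two families. This is the relation which \cite{LN} takes from Xue's conditional theorem \cite{Xue} and then transfers to Howard's classes by Castella's comparison \cite{Cas}.
\end{remark}

\end{document}
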